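\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\allowdisplaybreaks

\title[Sums of Neumann eigenvalues]{Optimal sets for sums and Riesz means of Neumann eigenvalues converge to a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study open sets of unit volume that almost maximize the sum of the first $n$ Neumann eigenvalues, or almost minimize a Neumann Riesz mean of order $\gamma\geq1$. In every dimension $d\geq2$, such sets converge in measure to a ball in the high energy limit, up to translations. No convexity, connectedness, boundedness or boundary regularity is assumed. This answers the Neumann case of a question of Frank and Larson for $\gamma\geq 1$. We also obtain two-term asymptotics for the optimal values. Their second coefficient is a positive surface tension, which we do not compute.
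\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $\Omega\subset\R^d$, $d\geq2$, be open and of finite measure, and let $H_\Omega$ be the Neumann Laplacian, defined by the form $\int_\Omega|\nabla u|^2$ on $H^1(\Omega)$. Its min-max values are denoted by $0=\mu_1(\Omega)\leq\mu_2(\Omega)\leq\dots$. They are the eigenvalues whenever the spectrum is discrete. This paper concerns the shape optimization problems
\begin{align}
S_n&:=\sup\bigg\{\sum_{k=1}^n\mu_k(\Omega)\,:\,\Omega\subset\R^d\text{ open},\ |\Omega|=1\bigg\},\label{eq:sums}\\
M_\gamma(\lambda)&:=\inf\Big\{\Tr(\lambda-H_\Omega)_+^\gamma\,:\,\Omega\subset\R^d\text{ open},\ |\Omega|=1\Big\},\label{eq:riesz}
\end{align}
where $\Tr(\lambda-H_\Omega)_+^\gamma=\sum_k(\lambda-\mu_k(\Omega))_+^\gamma\in[0,\infty]$ is the Riesz mean of order $\gamma$.

For $n=2$, the ball solves \eqref{eq:sums} by the theorem of Szeg\H{o} and Weinberger \cite{Szego,Weinberger}. At the other end of the spectrum, every fixed bounded Lipschitz domain satisfies
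\begin{align}\label{eq:weyl}
\Tr(\lambda-H_\Omega)_+^\gamma=L_{\gamma,d}|\Omega|\lambda^{\gamma+\frac d2}+\tfrac14L_{\gamma,d-1}\Per(\Omega)\lambda^{\gamma+\frac{d-1}2}+o(\lambda^{\gamma+\frac{d-1}2})
\end{align}
as $\lambda\to\infty$, for every $\gamma>0$ \cite{FLinv}. Here $L_{\gamma,d}=(2\pi)^{-d}\int_{\R^d}(1-|\xi|^2)_+^\gamma\,d\xi$. In view of the isoperimetric inequality, Frank and Larson \cite{FLnote} ask whether optimizers of \eqref{eq:riesz}, and of its Dirichlet counterpart, converge to a ball as $\lambda\to\infty$. Formula \eqref{eq:weyl} does not decide this, because an optimizer may have structure at the scale $\lambda^{-1/2}$ and below. We give an affirmative answer for \eqref{eq:riesz} with $\gamma\geq1$, and for \eqref{eq:sums}.

To our knowledge, all earlier convergence results for these problems restrict the class of competitors. After the work of Antunes and Freitas \cite{AF} on Dirichlet eigenvalues of rectangles, Neumann eigenvalues were treated for rectangles in \cite{BBG} and for cuboids in \cite{GL}. Larson \cite{Larson} studied Dirichlet Riesz means in classes of convex sets. The closest results are those of Frank and Larson. They proved convergence to a ball for both boundary conditions among convex sets, for $\gamma>0$ if $d=2$ and $\gamma\geq1/2$ if $d\geq3$ \cite{FLconvex}, and among disjoint unions of convex sets, for a range that includes $\gamma\geq1$ \cite{FLnote}. Their proofs use a version of \eqref{eq:weyl} that is uniform over convex sets. For arbitrary open sets one has Kr\"oger's inequality \cite{Kroger,Laptev},
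\begin{align}\label{eq:excess}
\E_\gamma(\Omega,\lambda):=\Tr(\lambda-H_\Omega)_+^\gamma-L_{\gamma,d}|\Omega|\lambda^{\gamma+\frac d2}\geq0\qquad(\gamma\geq1).
\end{align}
Lower bounds for the \emph{excess} $\E_\gamma$ are given in \cite{HS,FLconvex,FLP,GJL}, but they do not identify a limit shape.

Our approach treats the excess as a surface energy. We blow up the limit of an optimizing sequence at a boundary point, cut out a cell containing a piece of interface, and cover a large polytope with copies of it. This scheme is the blow-up method of Fonseca and M\"uller \cite{FM}, and we combine it with concentration-compactness \cite{Lions}. The difficulty lies in the cutting. Neumann eigenvalues have no domain monotonicity, rough sets can have any closed subset of $[0,\infty)$ as essential spectrum \cite{HSS}, and a cut through thin filaments can create infinitely many low eigenvalues. We handle the filaments by attaching them to a sheet of exponentially varying thickness. That such horns have a spectral gap is well known, see for instance \cite{DS}. The errors are then controlled by exponential weights in the manner of Agmon \cite{Agmon}.

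\subsection{Main results}
Throughout, $\B\subset\R^d$ is a ball of unit volume and $\Per$ is the perimeter in the sense of De Giorgi. We say that sets $\Omega_j$ \emph{converge to a ball} if $|(\Omega_j-x_j)\triangle\B|\to0$ for suitable $x_j\in\R^d$. Existence of optimizers is not needed, since the results apply to almost optimal sets.

\begin{theorem}[Riesz means]\label{thm:riesz}
Let $d\geq2$ and $\gamma\geq1$. There is a constant $\sigma_{\gamma,d}\in(0,\frac14L_{\gamma,d-1}]$ with the following properties.
\begin{enumerate}
\item As $\lambda\to\infty$,
\[
M_\gamma(\lambda)=L_{\gamma,d}\lambda^{\gamma+\frac d2}+\sigma_{\gamma,d}\Per(\B)\lambda^{\gamma+\frac{d-1}2}+o(\lambda^{\gamma+\frac{d-1}2}).
\]
\item If $\lambda_j\to\infty$ and $\Omega_j\subset\R^d$ are open sets of unit volume with
\[
\Tr(\lambda_j-H_{\Omega_j})_+^\gamma=M_\gamma(\lambda_j)+o(\lambda_j^{\gamma+\frac{d-1}2}),
\]
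then the sets $\Omega_j$ converge to a ball.
\end{enumerate}
\end{theorem}

Convergence in measure cannot be replaced by Hausdorff convergence of the sets or of their complements. Indeed, adding a tiny distant ball or removing a point does not affect almost optimality.

The case $\gamma=1$ yields the corresponding statement for sums. Let $\omega_d$ be the volume of the ball of radius one and put $\Lambda_n:=4\pi^2(n/\omega_d)^{2/d}$.

\begin{theorem}[Eigenvalue sums]\label{thm:sums}
Let $d\geq2$.
\begin{enumerate}
\item As $n\to\infty$,
\[
S_n=\frac d{d+2}\,n\Lambda_n-\sigma_{1,d}\Per(\B)\Lambda_n^{\frac{d+1}2}+o(n^{1+\frac1d}).
\]
\item If $\Omega_n\subset\R^d$ are open sets of unit volume with $\sum_{k=1}^n\mu_k(\Omega_n)=S_n+o(n^{1+1/d})$, then the sets $\Omega_n$ converge to a ball.
\end{enumerate}
\end{theorem}

The proofs have three ingredients. The excess controls the perimeter at the scale of the wavelength, which gives compactness (Section \ref{sec:excess}). It hardly increases when the spectral parameter is lowered slightly, uniformly over all open sets (Section \ref{sec:lower}). The gap created in this way allows us to cut and reassemble an interface (Section \ref{sec:cells}). The theorems are deduced in Section \ref{sec:proofs}.

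We do not decide whether $\sigma_{\gamma,d}=\frac14L_{\gamma,d-1}$, that is, whether a flat wall is the best boundary microstructure. The limit shape does not depend on this, because any microstructure can be rotated. The range $\gamma<1$ is not treated here.

\section{The excess in Kr\"oger's inequality}\label{sec:excess}

In this section we show that a bound of surface order on the excess leads to limit sets of finite perimeter. Constants $C$ depend only on $d$ and $\gamma\geq1$.

\subsection{Framework}
By scaling and by integration in $\lambda$,
\begin{align}
\E_\gamma(\Omega,\lambda)&=\lambda^\gamma\,\E_\gamma(\sqrt\lambda\,\Omega,1),\label{eq:scaling}\\
\E_\gamma(\Omega,\lambda)&=\gamma(\gamma-1)\lambda^{\gamma-1}\int_0^1(1-t)^{\gamma-2}\E_1(\Omega,t\lambda)\,dt\qquad(\gamma>1).\label{eq:AL}
\end{align}
We therefore keep $\lambda$ close to $1$ and let the volume grow. Extension by zero identifies $L^2(\Omega)$ with a subspace of $L^2(\R^d)$. The \emph{density} of a finite rank operator $Y\geq0$ is the diagonal $y$ of its kernel, so that $\Tr(\theta Y\theta)=\int\theta^2y$ for bounded real $\theta$. If $u$ is a real Neumann or Dirichlet eigenfunction with eigenvalue $\mu$, and $\theta$ is bounded, real and Lipschitz, then
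\begin{align}\label{eq:IMS}
\|\nabla(\theta u)\|^2=\mu\|\theta u\|^2+\int|\nabla\theta|^2u^2 .
\end{align}
We write $e_\xi(x)=(2\pi)^{-d/2}e^{i\xi\cdot x}$, restricted to the set under consideration. By Plancherel's theorem, $\Tr Y=\int\langle e_\xi,Ye_\xi\rangle\,d\xi$ for bounded $Y\geq0$ on $L^2(\Omega)$. The first lemma is Kr\"oger's argument with a cutoff.

\begin{lemma}\label{lem:local}
Let $0<\lambda\leq1$ and let $\chi$ be bounded, real and Lipschitz. Then
\[
\Tr\big(\chi(\lambda-H_\Omega)_+^\gamma\chi\big)\geq L_{\gamma,d}\lambda^{\gamma+\frac d2}\int_\Omega\chi^2-C\int_\Omega|\nabla\chi|^2 .
\]
The same holds for the Dirichlet Laplacian if $\chi\in H^1_0(\Omega)$.
\end{lemma}

\begin{proof}
We may assume $\int_\Omega\chi^2>0$. The Rayleigh quotient of $\chi e_\xi$ is $|\xi|^2+q$ with $q=\int_\Omega|\nabla\chi|^2/\int_\Omega\chi^2$. Jensen's inequality gives
\[
\langle\chi e_\xi,(\lambda-H_\Omega)_+^\gamma\chi e_\xi\rangle\geq(2\pi)^{-d}\big((\lambda-|\xi|^2)_+^\gamma-\gamma q\big)\int_\Omega\chi^2 .
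\]
Now integrate over $|\xi|<1$.
\end{proof}

\begin{lemma}\label{lem:density}
Let $\E_\gamma(\Omega,1)<\infty$ and $0<\eta<1$. The spectral projection $\Pi_\Omega=\one(H_\Omega\leq1-\eta/2)$ has finite rank, and its density is at most $C\one_\Omega+r_\Omega$, where
\[
r_\Omega\geq0,\qquad\int r_\Omega\leq2(2/\eta)^\gamma\,\E_\gamma(\Omega,1).
\]
\end{lemma}

\begin{proof}
We have $\Pi_\Omega\leq(2/\eta)^\gamma(1-H_\Omega)_+^\gamma$. The preceding proof with $\chi=1$ shows that the frequencies $|\xi|<1$ contribute at least $L_{\gamma,d}|\Omega|$ to $\Tr(1-H_\Omega)_+^\gamma$. Hence
\[
\int_{|\xi|>1}\langle e_\xi,\Pi_\Omega e_\xi\rangle\,d\xi\leq(2/\eta)^\gamma\E_\gamma(\Omega,1).
\]
Split each member of an orthonormal basis of the range of $\Pi_\Omega$ as $u_k=u_k'+u_k''$, with Fourier supports in $|\xi|\leq1$ and $|\xi|\geq1$. Bessel's inequality gives $\sum_k|u_k'(x)|^2\leq(2\pi)^{-d}\omega_d$. Thus $r_\Omega=2\sum_k|u_k''|^2$ has the required properties.
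\end{proof}

\subsection{A perimeter bound}
Kr\"oger's argument uses the diagonal entries of the Neumann form on plane waves. The off-diagonal entries detect the boundary. A perimeter bound of a similar kind for eigenvalue sums on the lattice is due to Freericks, Lieb and Ueltschi \cite{FLU}.

\begin{proposition}\label{prop:translate}
For every open $\Omega$ of finite measure and every $y\in\R^d$,
\[
\int_{\R^d}|\one_\Omega(x+y)-\one_\Omega(x)|\,dx\leq C(1+|y|)\,\E_\gamma(\Omega,1).
\]
\end{proposition}

\begin{proof}
If $\gamma>1$, then \eqref{eq:AL} provides $t\in[\frac14,\frac12]$ with $\E_1(\Omega,t)\leq C\E_\gamma(\Omega,1)$. By \eqref{eq:scaling} it thus suffices to treat $\gamma=1$. By the triangle inequality we may assume $|y|\leq1$.

Let $D=\E_1(\Omega,1)<\infty$, $X=(1-H_\Omega)_+$ and $Y=(H_\Omega-1)_+$. For all $\xi,\xi'$,
\begin{align}\label{eq:offdiag}
(\xi\cdot\xi'-1)\langle e_\xi,e_{\xi'}\rangle=\langle Y^{1/2}e_\xi,Y^{1/2}e_{\xi'}\rangle-\langle X^{1/2}e_\xi,X^{1/2}e_{\xi'}\rangle .
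\end{align}
Taking $\xi'=\xi$ and integrating over $|\xi|<1$, we find
\[
D=\int_{|\xi|<1}\|Y^{1/2}e_\xi\|^2\,d\xi+\int_{|\xi|>1}\|X^{1/2}e_\xi\|^2\,d\xi .
\]
Let $v\in L^2(\Omega)$. Since $X\leq1$, we have $\int|\langle X^{1/2}e_\xi,v\rangle|^2d\xi\leq\|v\|^2$. Since $Y\leq H_\Omega$, there is $V\in L^2(\Omega;\mathbb C^d)$ with $\|V\|\leq\|v\|$ and $\langle v,Y^{1/2}w\rangle=\langle V,\nabla w\rangle$ for all $w\in H^1(\Omega)$. Therefore $\int|\langle v,Y^{1/2}e_{\xi'}\rangle|^2|\xi'|^{-2}d\xi'\leq\|v\|^2$. Applying these two bounds in \eqref{eq:offdiag} yields
\[
\iint_{|\xi|<1<|\xi'|}\frac{(\xi\cdot\xi'-1)^2}{|\xi'|^2}\,|\langle e_\xi,e_{\xi'}\rangle|^2\,d\xi\,d\xi'\leq4D .
\]
The left side is a constant multiple of $\int k(\zeta)|\widehat{\one_\Omega}(\zeta)|^2d\zeta$, where
\[
k(\zeta)=\int_{|\xi|<1<|\xi+\zeta|}\frac{(\xi\cdot(\xi+\zeta)-1)^2}{|\xi+\zeta|^2}\,d\xi .
\]
This function is continuous and positive for $\zeta\neq0$, and it tends to $\int_{|\xi|<1}\xi_1^2\,d\xi$ at infinity. So $\int_{|\zeta|>\kappa}|\widehat{\one_\Omega}|^2\leq C_\kappa D$ for every $\kappa>0$.

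Fix $\beta\in C_c^\infty(\R^d;[0,1])$ with $\beta=1$ on the unit ball, and define $f$ by $\hat f(\zeta)=\beta(\zeta/\kappa)\widehat{\one_\Omega}(\zeta)$. Then $|\nabla f|\leq C\kappa\leq\frac12$ for a suitable $\kappa=\kappa(d)$, and $\|\one_\Omega-f\|^2\leq CD$. If $\one_\Omega(x+y)\neq\one_\Omega(x)$, then $|\one_\Omega-f|\geq\frac14$ at $x$ or at $x+y$. Chebyshev's inequality finishes the proof.
\end{proof}

For $m\in\mathbb N$, let $F_m(\Omega)$ be the interior of the union of those closed cubes of the lattice $m\mathbb Z^d$ in which $\Omega$ occupies more than half of the volume. There are finitely many such cubes.

\begin{corollary}\label{cor:cubes}
With $D=\E_\gamma(\Omega,1)$ we have $|\Omega\triangle F_m(\Omega)|\leq CmD$ and $\Per(F_m(\Omega))\leq CD$.
\end{corollary}

\begin{proof}
For lattice cubes $Q,Q'$ put $I(Q,Q')=\int_Q\int_{Q'}|\one_\Omega(x)-\one_\Omega(x')|\,dx'dx$. By Proposition \ref{prop:translate}, the sum of $I(Q,Q')$ over equal or adjacent cubes is at most $Cm^{d+1}D$. Now $I(Q,Q)\geq m^d\min\{|Q\cap\Omega|,|Q\setminus\Omega|\}$, and $I(Q,Q')\geq m^{2d}/4$ if exactly one of $Q,Q'$ is selected.
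\end{proof}

\begin{proposition}\label{prop:compact}
Let $|\Omega_j|=R_j^d\to\infty$ and $R_j^{1-d}\E_\gamma(\Omega_j,1)\to\Theta<\infty$. After passing to a subsequence, there are at most countably many sets $E_i$ of positive measure and points $x_j^i$, with $|x_j^i-x_j^{i'}|\to\infty$ for $i\neq i'$, such that
\[
R_j^{-1}\Omega_j-x_j^i\to E_i\ \text{ in }L^1_{\rm loc},\qquad\sum_i|E_i|=1,\qquad\sum_i\Per(E_i)\leq C\Theta .
\]
\end{proposition}

\begin{proof}
By Corollary \ref{cor:cubes}, we may replace $R_j^{-1}\Omega_j$ by $G_j=R_j^{-1}F_1(\Omega_j)$. These sets satisfy $|G_j|\to1$ and $\limsup\Per(G_j)\leq C\Theta$. List unit lattice cubes $Q_{j,1},Q_{j,2},\dots$ covering $G_j$ so that $v_{j,k}=|G_j\cap Q_{j,k}|$ is non-increasing in $k$. For large $j$ we have $v_{j,k}\leq2/k$. For $K\geq4$, the relative isoperimetric inequality gives
\begin{align}\label{eq:tail}
\sum_{k>K}v_{j,k}\leq(2/K)^{1/d}\sum_{k>K}v_{j,k}^{(d-1)/d}\leq CK^{-1/d}\Per(G_j).
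\end{align}
Let $y_{j,k}$ be the center of $Q_{j,k}$. By a diagonal argument, we may assume that $G_j-y_{j,k}$ converges in $L^1_{\rm loc}$ for every $k$, and that every difference $y_{j,k}-y_{j,k'}$ is eventually constant or tends to infinity. Call $k,k'$ equivalent in the first case. Keep one index from each class and discard limits of measure zero. Lower semicontinuity gives $\sum|E_i|\leq1$ and the perimeter bound, and \eqref{eq:tail} gives $\sum|E_i|\geq1$.
\end{proof}

\section{Lowering the spectral parameter}\label{sec:lower}

The excess at $\lambda=1$ gives no upper bound for the amount of spectrum just above $1$, and a small change of the set could push this spectrum below $1$. For this reason the cutting will be done at a slightly smaller parameter. The following proposition shows that little is lost.

\begin{proposition}\label{prop:lower}
Let $m\geq2$ be an integer and $\eta=m^{-d-2}$. For every open $\Omega$ of finite measure,
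\[
\E_\gamma(\Omega,1-\eta)\leq(1+C/m)\,\E_\gamma(\Omega,1).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:scaling} and \eqref{eq:AL} it suffices to treat $\gamma=1$. Let $D=\E_1(\Omega,1)<\infty$ and
\[
f(\mu)=(1-\mu)_+-(1-\eta-\mu)_+=\int_{1-\eta}^1\one(\mu<\lambda)\,d\lambda,\qquad L_f=L_{1,d}\big(1-(1-\eta)^{1+\frac d2}\big).
\]
We have to show that
\begin{align}\label{eq:goal}
\Tr f(H_\Omega)\geq L_f|\Omega|-CD/m .
\end{align}
Note that $L_f\leq C\eta$. Put $F=F_m(\Omega)$. If $F$ is empty, then $|\Omega|\leq CmD$ and \eqref{eq:goal} is trivial. Otherwise let $H_0$ be the Dirichlet Laplacian on $F$. Let $w_k$ be its real orthonormal eigenfunctions with eigenvalues $a_k<1$, let $\mathcal V$ be their span, and let $P$ be the projection onto $\mathcal V$. Comparison with the free heat kernel gives $\sum_kw_k^2\leq C$. By \eqref{eq:IMS}, it follows that
\begin{align}\label{eq:kinetic}
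\sum_k\int_Q|\nabla w_k|^2\leq C\qquad\text{for every unit cube }Q.
\end{align}

\textbf{Step 1: the bound for $H_0$.} Let $\chi(x)=\min\{1,\dist(x,\R^d\setminus F)/m\}$. The boundary of $F$ consists of at most $Cm^{1-d}D$ faces of side $m$. Hence $\int|\nabla\chi|^2\leq CD/m$ and $\int\chi^2\geq|\Omega|-CmD$. For $\lambda=1-\eta$, identity \eqref{eq:IMS} and Bessel's inequality give
\begin{align*}
\sum_{a_k<\lambda}(\lambda-a_k)\|\chi w_k\|^2&\leq\int(\lambda-|\xi|^2)\sum_{a_k<\lambda}|\langle\chi e_\xi,w_k\rangle|^2\,d\xi+C\int|\nabla\chi|^2\\
&\leq L_{1,d}\lambda^{1+\frac d2}\int\chi^2+CD/m .
\end{align*}
Lemma \ref{lem:local} gives the opposite bound, with the same error, for $\lambda=1$. Since $f\geq0$, subtracting the two yields
\begin{align}\label{eq:step1}
\Tr f(H_0)\geq\sum_kf(a_k)\|\chi w_k\|^2\geq L_f|\Omega|-CD/m .
\end{align}

\textbf{Step 2: holes as a potential.} Let $K=F\setminus\Omega$. For $w\in\mathcal V$ and $0<\lambda\leq1$,
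\[
\int_\Omega(|\nabla w|^2-\lambda|w|^2)\leq\int_F(|\nabla w|^2-\lambda|w|^2)+\int_K|w|^2 .
\]
By the min-max principle, $H_\Omega$ has at least as many eigenvalues below $\lambda$ as the operator $H_0+P\one_KP$ on $\mathcal V$. Thus
\begin{align}\label{eq:step2}
\Tr f(H_\Omega)\geq\Tr_{\mathcal V}f(H_0+P\one_KP).
\end{align}

\textbf{Step 3: removing the potential.} Call a unit lattice cube $Q\subset\overline F$ exceptional if $\dist(Q,\partial F)<m$ or $|Q\cap\Omega|\leq\frac12$. By Corollary \ref{cor:cubes} there are at most $CmD$ exceptional cubes. The part $K'$ of $K$ outside these cubes satisfies $|K'|\leq|F_1(\Omega)\setminus\Omega|\leq CD$.

Divide each exceptional cube into $m^d$ cubes of side $1/m$ and apply the Poincar\'e inequality on each. Together with \eqref{eq:kinetic}, this gives $P\one_{K\setminus K'}P\leq B_0+B_1$, where $B_0,B_1\geq0$ and
\[
\operatorname{rank}B_0\leq Cm^{d+1}D,\qquad\Tr B_1\leq Cm^{-2}\cdot mD .
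\]
Next write $P=P_2+P_3$, where $P_2$ corresponds to the eigenvalues $a_k\geq1-1/m$. Then $P\one_{K'}P\leq B_2+B_3$ with $B_i=2P_i\one_{K'}P_i$, and $\Tr B_3\leq CD$.

We claim that $\Tr B_2\leq CD/m$. Fix an even Schwartz function $\zeta\geq0$ with $\zeta\geq1$ on $[-1,1]$ and $\operatorname{supp}\hat\zeta\subset(-1,1)$. Then $P_2\leq p(\sqrt{H_0})$ for $p(s)=\zeta(m(s-1))+\zeta(m(s+1))$. Points of $K'$ have distance at least $m$ from $\partial F$. By finite propagation speed, the diagonal of the kernel of $p(\sqrt{H_0})$ at such points equals its value in $\R^d$, namely $(2\pi)^{-d}\int p(|\xi|)\,d\xi\leq C/m$. This proves the claim.

The function $f$ is non-increasing and $1$-Lipschitz, with values in $[0,\eta]$. Therefore
\[
\Tr_{\mathcal V}f(H_0+P\one_KP)\geq\Tr_{\mathcal V}f(H_0+B_3)-\eta\operatorname{rank}B_0-\Tr B_1-\Tr B_2 ,
\]
and the last three terms are at most $CD/m$. The operator $H_0+B_3$ commutes with $P_3$ and equals $H_0$ on the range of $P_2$. On the range of $P_3$ we have $H_0\leq1-1/m$ and $f(H_0)=\eta$. There, at most $\Tr B_3/(m^{-1}-\eta)\leq CmD$ eigenvalues of $H_0+B_3$ exceed $1-\eta$. Hence $\Tr_{\mathcal V}f(H_0+B_3)\geq\Tr f(H_0)-C\eta mD$. Together with \eqref{eq:step1} and \eqref{eq:step2}, this proves \eqref{eq:goal}.
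\end{proof}

\section{Cutting and reassembling an interface}\label{sec:cells}

We now show that an excess per unit area which is achieved along some limit set can also be achieved along any convex polytope.

\subsection{Cell framework}
Throughout this section $\eta\in(0,\frac14)$ is fixed, and we put
\[
g(\mu)=(1-\eta-\mu)_+^\gamma,\quad L_g=L_{\gamma,d}(1-\eta)^{\gamma+\frac d2},\quad\delta=\frac\eta{16},\quad b=\frac8{\sqrt\delta},\quad c=\sqrt{\frac\eta2}.
\]
Constants $C$ may now depend on $\eta$. Constants $C_\ell$ may in addition depend on an integer $\ell\geq2$. For an open set $\Omega$ of finite measure with $\E_\gamma(\Omega,1)<\infty$, define the localized excess
\[
\nu_\Omega(\chi)=\Tr(\chi g(H_\Omega)\chi)-L_g\int_\Omega\chi^2 .
\]
It is linear in $\chi^2$, and $\nu_\Omega(1)=\E_\gamma(\Omega,1-\eta)$. Lemma \ref{lem:local} states that
\begin{align}\label{eq:nu}
\nu_\Omega(\chi)\geq-C\int_\Omega|\nabla\chi|^2 .
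\end{align}

Write $x=(x',z)\in\R^{d-1}\times\R$. Given integers $h\geq\ell$ and $A\in\ell\mathbb N$, let
\[
\Gamma=(0,A)^{d-1},\qquad a=A^{d-1},\qquad t(x_1)=\exp\big(-b\dist(x_1,\ell\mathbb Z)\big).
\]
Define Lipschitz functions $\alpha$ and $\varphi=\cos\alpha$ by
\[
\alpha(x)=\frac\pi2\min\bigg\{1,\ \max\Big\{0,\ -\frac z\ell,\ 1-\dist(x',\R^{d-1}\setminus\Gamma),\ \frac{z-h}{t(x_1)}\Big\}\bigg\}.
\]
Then
\begin{align*}
Z&:=\{\varphi>0\}=\{x'\in\Gamma,\ -\ell<z<h+t(x_1)\},\\
Z^0&:=\{\varphi=1\}=[1,A-1]^{d-1}\times[0,h].
\end{align*}
The open set $Z\setminus Z^0$ consists, up to a null set, of the \emph{floor} ($z<0$), the \emph{wall} ($0<z<h$) and the \emph{roof} ($z>h$). We have $|\nabla\alpha|\leq\pi/2$ on floor and wall, and $|\nabla\alpha|\leq C_\ell$ on the roof. On the \emph{inner floor}, where $x'\in[1,A-1]^{d-1}$, we have $\alpha=-\pi z/(2\ell)$.

Let $r_\Omega$ be as in Lemma \ref{lem:density}. We call $(\Omega,A,h)$ an \emph{$(\ell,\varepsilon)$-cell} if $h+\ell\leq\varepsilon A$ and
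\begin{align}\label{eq:cell}
|\text{floor}\setminus\Omega|+\int_{\Omega\cap Z}e^{-c|z-h|}\,dx+\int_Ze^{-c\dist(x,\R^d\setminus Z^0)}r_\Omega\,dx\leq\varepsilon a .
\end{align}
Thus $\Omega$ almost fills the floor and has little volume near the roof. In particular $|\Omega\cap\text{roof}|\leq C\varepsilon a$.

\subsection{Extraction of a cell}

\begin{proposition}\label{prop:extract}
In the situation of Proposition \ref{prop:compact}, let $s>0$ satisfy
\[
\limsup_{j\to\infty}R_j^{1-d}\E_\gamma(\Omega_j,1-\eta)<s\sum_i\Per(E_i).
\]
Then for all $\ell\geq2$ and $\varepsilon>0$ there is an $(\ell,\varepsilon)$-cell $(\Omega,A,h)$ with $\nu_\Omega(\varphi)\leq(s+C/\ell)a$.
\end{proposition}

\begin{proof}
It suffices to treat $\varepsilon<\frac14$ small in terms of $\ell$ and $s$. Let $\kappa>0$, to be chosen below. Consider closed cubes $K$ of side $\varrho$, centered at a point of the reduced boundary $\partial^*E_i$, with one axis along the normal. By De Giorgi's structure theorem \cite[Chapter 15]{Maggi}, as $\varrho\to0$ we have $\mathcal H^{d-1}(\partial^*E_i\cap K)=(1+o(1))\varrho^{d-1}$, and $E_i\cap K$ differs from the inner half of $K$ by a set of measure $o(\varrho^d)$. Morse's covering theorem \cite{Morse} therefore yields finitely many such cubes $K_k$, of sides $\varrho_k$, with the following properties. Cubes belonging to the same $E_i$ are disjoint. In $K_k$ the above difference has measure less than $\kappa\varrho_k^d$. Finally,
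\begin{align}\label{eq:cover}
\limsup_{j\to\infty}R_j^{1-d}\E_\gamma(\Omega_j,1-\eta)<s\sum_k\varrho_k^{d-1}.
\end{align}

For large $j$, the cubes $K_{j,k}=R_j(K_k+x_j^{i(k)})$ have mutual distances larger than $2\kappa'R_j$, for some $\kappa'>0$ independent of $j$. Put
\[
\chi_k(x)=\cos\Big(\frac\pi2\min\Big\{1,\frac{\dist(x,K_{j,k})}{\kappa'R_j}\Big\}\Big),\qquad\chi_0=\Big(1-\sum_{k\geq1}\chi_k^2\Big)^{1/2}.
\]
All these functions have gradients of size $O(1/R_j)$. Applying \eqref{eq:nu} to $\chi_0$ gives
\[
\sum_{k\geq1}\nu_{\Omega_j}(\chi_k)\leq\E_\gamma(\Omega_j,1-\eta)+O(R_j^{d-2}).
\]
By \eqref{eq:cover}, there is $k\geq1$ such that $\nu_{\Omega_j}(\chi_k)\leq sM^{d-1}$ for infinitely many $j$, where $M=\varrho_kR_j$. Take such a $j$, large, and write $\Omega=\Omega_j$, $\chi=\chi_k$. In suitable coordinates, $K_{j,k}=[-M/2,M/2]^d$, and $\Omega$ differs from $\{z<0\}$ in this cube by a set of measure at most $\kappa M^d$.

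We choose the position of the cell by averaging. Pick integers $z_\pm$ with $\varepsilon M/8\leq\pm z_\pm\leq\varepsilon M/4$, and a multiple $A$ of $\ell$ in $[(1-\varepsilon)M,M]$, independently and uniformly. Put $h=z_+-z_-$, and translate $Z$ so that its base $\Gamma\times\{0\}$ becomes $(-A/2,A/2)^{d-1}\times\{z_-\}$. For large $j$ we have $Z\subset K_{j,k}$, $h\geq\ell$ and $h+\ell\leq\varepsilon A$.

The first two terms in \eqref{eq:cell} have total mean at most $C\ell\kappa\varepsilon^{-1}M^{d-1}+M^de^{-c\varepsilon M/8}$. On $Z$, the weight in the third term is at most $e^{c\ell}\sum_Je^{-c\dist(x,J)}$, where $J$ runs over the $2d$ hyperplanes bounding $Z^0$. So the third term has mean at most $C_\ell(\varepsilon M)^{-1}\int r_\Omega=O(M^{d-2})$. If $\kappa$ is a small multiple of $\varepsilon^2/\ell$ and $j$ is large, some choice therefore satisfies \eqref{eq:cell}.

Since $\chi=1$ on $Z$, we have $\chi^2=\varphi^2+(\chi\sin\alpha)^2$. By \eqref{eq:nu},
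\[
\nu_\Omega(\varphi)\leq\nu_\Omega(\chi)+C\int_\Omega(|\nabla\chi|^2+|\nabla\alpha|^2)\leq sM^{d-1}+O(M^{d-2})+\frac{Ca}\ell+C_\ell\varepsilon a .
\]
As $M\leq A/(1-\varepsilon)$, the claim follows for small $\varepsilon$ and large $j$.
\end{proof}

\subsection{Assembly of cells}

\begin{proposition}\label{prop:assemble}
For every $\ell\geq2$ there is $\varepsilon>0$ with the following property. Let $(\Omega,A,h)$ be an $(\ell,\varepsilon)$-cell with $\nu_\Omega(\varphi)\leq sa$, where $s>0$, and let $P$ be a bounded open convex polytope. Then there are bounded open sets $U_R$ with $|U_R|=R^d|P|+O(R^{d-1})$ and
\[
\limsup_{R\to\infty}R^{1-d}\E_\gamma(U_R,1-\eta)\leq(s+C/\ell)\Per(P).
\]
\end{proposition}

We first describe the sets. Constants implicit in $O(\cdot)$ may depend on $P$ and on the cell. Put $\mathcal A=\Per(RP)$. Tile each facet of $RP$ by copies of $\Gamma$, and keep the tiles lying in the facet at distance at least $R_0$ from its relative boundary. On each remaining tile, place a copy of the cell by a rigid motion, with the $z$-axis pointing outwards. Denote the transported objects by $\Omega_i$, $Z_i$, $Z_i^0$, $\varphi_i$, $\Pi_i$, $r_i$, for $1\leq i\leq N$. Then $Na\leq\mathcal A$.

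We take $R_0=R_0(P,\ell)$ so large that every floor lies in $RP$, and the unique nearest boundary point of a floor point is its projection onto the tile. By this and the convexity of $P$, the sets $Z_i$ are disjoint. Define
\[
U=U_R=RP\cup\bigcup_{i=1}^N\Big((Z_i\setminus Z_i^0)\cup(\Omega_i\cap Z_i)\Big).
\]
If $v\in H^1(U)$, then $\varphi_iv$, extended by zero, belongs to $H^1(\Omega_i)$. To see this, replace $\varphi_i$ by $(\varphi_i-\kappa)_+$, which has compact support in $Z_i$, and let $\kappa\searrow0$.

Cut each roof along $x_1\in\frac\ell2\mathbb Z$ and along $x_2,\dots,x_{d-1}\in\mathbb Z$. This produces $2a/\ell$ \emph{pieces}, each congruent to the Lipschitz domain
\[
T=\{(p,q):0<p<\ell/2,\ 0<q<e^{-bp}\}\times(0,1)^{d-2}.
\]
The \emph{root} $T_0=T\cap\{p<1\}$ does not depend on $\ell$.

If $G$ is a piece or a unit cube and $S\subset G$, then H\"older's inequality and the embedding $H^1(G)\subset L^{2d/(d-1)}(G)$ give
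\begin{align}\label{eq:holder}
\int_Sv^2\leq C_G|S|^{1/d}\|v\|_{H^1(G)}^2 .
\end{align}
Hence we can fix $\tau=\tau(\ell)\in(0,\ell^{-4d}]$ such that, for each piece $T$ of the $i$-th roof with $|T\cap\Omega_i|\leq\tau$,
\begin{align}\label{eq:good}
\int_{T\cap\Omega_i}|\nabla\varphi_i|^2v^2\leq\delta^2\|v\|_{H^1(T)}^2 .
\end{align}
Such pieces are called \emph{good}. A unit lattice cube $Q$ of the $i$-th inner floor is called \emph{good} if $|Q\setminus\Omega_i|\leq\tau$. The other pieces and inner floor cubes are \emph{bad}. By \eqref{eq:cell}, at most $C_\ell\varepsilon\mathcal A$ of them are bad.

The proof of the proposition needs two lemmas. The first says that a piece carries low energy states only at its root.

\begin{lemma}\label{lem:horn}
For real $v\in H^1(T)$ we have $\int_Tv^2\leq4\int_{T_0}v^2+\frac\delta4\int_T|\nabla v|^2$.
\end{lemma}

\begin{proof}
The vector field $V=\min\{p,1\}\,(\partial_p-bq\,\partial_q)$ points outwards at $p=\ell/2$ and has no flux through the rest of $\partial T$. Moreover $|V|\leq1+pbe^{-bp}\leq2$ and $\operatorname{div}V\leq-b+(b+1)\one_{T_0}$. From $\int_T\operatorname{div}(v^2V)\geq0$ we obtain
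\[
b\int_Tv^2\leq(b+1)\int_{T_0}v^2+4\int_T|v||\nabla v|\leq2b\int_{T_0}v^2+\frac b2\int_Tv^2+\frac8b\int_T|\nabla v|^2 .
\]
It remains to note that $16/b^2=\delta/4$.
\end{proof}

The second lemma bounds the local energy of the low eigenfunctions of $U$. This is where the gap between $1-\eta$ and $1$ enters.

\begin{lemma}\label{lem:apriori}
The spectrum of $H_U$ below $1-\eta$ consists of finitely many eigenvalues $\mu_k$, counted with multiplicity. Let $u_k$ be corresponding real orthonormal eigenfunctions, and put $\M(S)=\sum_k\int_S(u_k^2+|\nabla u_k|^2)$.
\begin{enumerate}
\item If $S\subset U\setminus\bigcup_iZ_i^0$ is covered by $n$ unit balls, then $\M(S)\leq Cn+C_\ell\varepsilon\mathcal A$.
\item If $S$ is the union of all roofs, then $\M(S)\leq C\mathcal A/\ell+C_\ell\varepsilon\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: a lower bound for the form.} Let $v\in H^1(U)$ be real, and let $U'$ be the union of $RP$, the walls and the roofs. We have
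\begin{align*}
\|v\|^2&\leq\sum_i\int_{\Omega_i}\varphi_i^2v^2+\int_{U'}v^2,\\
\Big(1-\frac\eta2\Big)\int_{\Omega_i}\varphi_i^2v^2&\leq\int_{\Omega_i}|\nabla(\varphi_iv)|^2+\|\Pi_i\varphi_iv\|^2 .
\end{align*}
Consequently,
\begin{align}\label{eq:crude}
\Big(1-\frac\eta2\Big)\|v\|^2\leq(1+\delta)\|\nabla v\|^2+\sum_i\|\Pi_i\varphi_iv\|^2+\int_{U'}\Big(1+\frac2\delta\sum_i\one_{\Omega_i}|\nabla\varphi_i|^2\Big)v^2 .
\end{align}
We split $U'$ into disjoint sets $G$ and bound the last integral over each $G$ by $3\delta\int_G|\nabla v|^2+\langle v,Y_Gv\rangle$, with $Y_G\geq0$ of finite rank.

On $RP$ and on the walls, the coefficient of $v^2$ is at most $C$. Cut $RP$, and each unit cube of a wall, by a lattice of small mesh depending only on $d$ and $\eta$. On each resulting convex set $G$ we have $\int_G|v-\bar v|^2\leq\pi^{-2}(\operatorname{diam}G)^2\int_G|\nabla v|^2$, where $\bar v$ is the mean \cite{PW,Bebendorf}. So we can take for $Y_G$ the projection onto the constants on $G$, multiplied by $C$.

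On a good piece, \eqref{eq:good} and Lemma \ref{lem:horn} bound the integral by $\frac52\delta\int_T|\nabla v|^2+8\int_{T_0}v^2$. We take $Y_G=(8-\frac\delta2H_{T_0})_+$, which is supported in the root and has trace at most $C$. On a bad piece we take $Y_G=(C_\ell-\delta H_T)_+$, whose trace depends only on $d$, $\eta$ and $\ell$.

Let $Y=\sum_GY_G+\sum_i\varphi_i\Pi_i\varphi_i$. Since $4\delta=\eta/4$, inequality \eqref{eq:crude} implies
\begin{align}\label{eq:form}
\|\nabla v\|^2\geq(1-3\eta/4)\|v\|^2-\langle v,Yv\rangle .
\end{align}
This proves the first assertion.

\textbf{Step 2: exponential weights.} Let $\theta(x)=e^{-c\dist(x,S)/2}$, so that $|\nabla\theta|^2\leq\frac\eta8\theta^2$. By \eqref{eq:IMS} we have $\|\nabla(\theta u_k)\|^2\leq(1-7\eta/8)\|\theta u_k\|^2$. With \eqref{eq:form} this gives $\frac\eta8\|\theta u_k\|^2\leq\langle u_k,\theta Y\theta u_k\rangle$. Moreover $\|\theta\nabla u_k\|\leq2\|\theta u_k\|$. Summing over $k$, we get
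\begin{align}\label{eq:agmon}
\M(S)\leq C\int e^{-c\dist(x,S)}y(x)\,dx ,
\end{align}
where $y$ is the density of $Y$. By Step 1 and Lemma \ref{lem:density},
\[
y\leq y_{RP}+y_{\rm wall}+y_{\rm root}+C\sum_i\one_{\Omega_i\cap Z_i}+y_{\rm bad}+\sum_i\one_{Z_i}r_i ,
\]
where the subscripts indicate which operators $Y_G$ contribute.

Each of the first four terms has integral at most $C$ over any unit ball. So they contribute at most $Cn$ to \eqref{eq:agmon}. The fifth term has total integral at most $C_\ell\varepsilon\mathcal A$. Since $S$ avoids $Z_i^0$, the last term contributes at most $CN\varepsilon a\leq C\varepsilon\mathcal A$ by \eqref{eq:cell}. This proves (1).

For (2) we estimate the first four terms differently. We have $\int y_{\rm root}\leq C\mathcal A/\ell$ and $\int y_{\rm wall}\leq CNhA^{d-2}\leq C\varepsilon\mathcal A$. The roofs are covered by $C\mathcal A$ unit balls and have distance at least $h\geq\ell$ from $RP$. Hence $y_{RP}$ contributes at most $Ce^{-c\ell/2}\mathcal A$. Finally, a point $x\in Z_i$ at height $z$ has distance $z_+$ from $RP$. So $\dist(x,S)\geq(h-z_+)_+\geq|z-h|-\ell$, and by \eqref{eq:cell} the fourth term contributes at most $C_\ell\varepsilon\mathcal A$.
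\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:assemble}]
The statement about the volume is clear. Let
\[
\psi(x)=\sin\Big(\frac\pi2\min\Big\{1,\frac{\dist(x,\R^d\setminus RP)}\ell\Big\}\Big).
\]
Then $\psi^2+\sum_i\varphi_i^2\leq1$, with equality on the inner floors. For $u\in H^1(U)$, consider $Ju=(\psi u,\varphi_1u,\dots,\varphi_Nu)$. It lies in the form domain of
\[
\widetilde H=(-\Delta)\oplus\bigoplus_iH_{\Omega_i}\quad\text{on}\quad L^2(\R^d)\oplus\bigoplus_iL^2(\Omega_i).
\]
On $U$ define
\begin{gather*}
w=1-\psi^2-\sum_i\one_{\Omega_i}\varphi_i^2\geq0,\qquad V=\nabla\psi^2+\sum_i\one_{\Omega_i}\nabla\varphi_i^2,\\
W=|\nabla\psi|^2+\sum_i\one_{\Omega_i}|\nabla\varphi_i|^2 .
\end{gather*}
For the eigenfunctions of Lemma \ref{lem:apriori} we have
\[
\|Ju_k\|^2=1-\int wu_k^2,\qquad\|\widetilde H^{1/2}Ju_k\|^2\leq\mu_k+\int\big(|V||u_k||\nabla u_k|+Wu_k^2\big).
\]
The convex function $g$ lies above its tangent at $\mu_k$, whose slope belongs to $[-\gamma,0]$. Therefore
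\[
g(\mu_k)\leq\langle Ju_k,g(\widetilde H)Ju_k\rangle+C\int\big((w+W)u_k^2+|V||u_k||\nabla u_k|\big).
\]
Since the $u_k$ are orthonormal, the first terms on the right sum to at most
\[
L_g\int\psi^2+\sum_i\Tr(\varphi_ig(H_{\Omega_i})\varphi_i)=L_g\int_U(1-w)+N\nu_\Omega(\varphi)\leq L_g|U|+s\mathcal A .
\]
It follows that
\begin{align}\label{eq:main}
\E_\gamma(U,1-\eta)\leq s\mathcal A+C\sum_k\int_U\big((w+W)u_k^2+|V||u_k||\nabla u_k|\big).
\end{align}
The integrand vanishes almost everywhere on $\{\psi=1\}$ and on the sets $\Omega_i\cap Z_i^0$. The rest of $U$ falls into four parts.

\textbf{Good floor cubes.} On such a cube $Q$ we have $W\leq C\ell^{-2}$, while $w$ and $V$ are bounded and supported in $Q\setminus\Omega_i$. By \eqref{eq:holder} and $\tau\leq\ell^{-4d}$, the integral over $Q$ is at most $C\ell^{-2}\|u_k\|_{H^1(Q)}^2$. The floors are covered by $C\ell\mathcal A$ unit balls. By Lemma \ref{lem:apriori}(1), the total contribution is at most $C\mathcal A/\ell+C_\ell\varepsilon\mathcal A$.

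\textbf{Good roof pieces.} On the $i$-th roof the integrand is at most
\[
u_k^2+|\nabla u_k|^2+2\cdot\one_{\Omega_i}|\nabla\varphi_i|^2u_k^2 .
\]
By \eqref{eq:good} and Lemma \ref{lem:apriori}(2), the good pieces contribute at most $C\mathcal A/\ell+C_\ell\varepsilon\mathcal A$.

\textbf{Remaining parts of the cells.} These are the bad pieces, the bad floor cubes, the walls, and the parts of the floors below the walls. Together they are covered by $C_\ell\varepsilon\mathcal A$ unit balls, and $w+W+|V|\leq C_\ell$. By Lemma \ref{lem:apriori}(1), they contribute at most $C_\ell\varepsilon\mathcal A$.

\textbf{The uncovered collar.} Up to a null set, the points of $RP$ with $\psi<1$ that lie in no floor are within a bounded distance of the $(d-2)$-dimensional faces of $RP$. They are covered by $O(R^{d-2})$ unit balls and contribute at most $C_\ell\varepsilon\mathcal A+O(R^{d-2})$.

Altogether, \eqref{eq:main} gives $\E_\gamma(U,1-\eta)\leq(s+C/\ell+C_\ell\varepsilon)\mathcal A+O(R^{d-2})$. We choose $\varepsilon$ with $C_\ell\varepsilon\leq1/\ell$.
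\end{proof}

\section{Convergence to the ball}\label{sec:proofs}

Let $I(v)=\inf\{\E_\gamma(\Omega,1):\Omega\text{ open},\ |\Omega|=v\}$. Both theorems rest on the following comparison.

\begin{proposition}\label{prop:compare}
In the situation of Proposition \ref{prop:compact},
\[
\limsup_{v\to\infty}v^{-\frac{d-1}d}I(v)\leq\Theta\,\frac{\Per(\B)}{\sum_i\Per(E_i)} .
\]
\end{proposition}

\begin{proof}
Fix $m\geq2$ and $\eta=m^{-d-2}$. Let $s>(1+C/m)\Theta/\sum_i\Per(E_i)$, with the constant $C$ of Proposition \ref{prop:lower}. Then the hypothesis of Proposition \ref{prop:extract} holds. Fix $\ell$ and a bounded open convex polytope $P$ of unit volume. Propositions \ref{prop:extract} and \ref{prop:assemble} provide bounded open sets $U_R$ with $|U_R|=R^d+O(R^{d-1})$ and
\[
\limsup_{R\to\infty}R^{1-d}\E_\gamma(U_R,1-\eta)\leq(s+C_\eta/\ell)\Per(P).
\]
Given a large $v$, choose $R$ such that $0<v-(1-\eta)^{d/2}|U_R|=O(R^{d-1})$. Add to $\sqrt{1-\eta}\,U_R$ a disjoint ball of the missing volume. By \eqref{eq:weyl} and \eqref{eq:scaling}, the excess of this ball is $o(R^{d-1})$. The excess is additive over disjoint open sets, so \eqref{eq:scaling} gives
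\[
\limsup_{v\to\infty}v^{-\frac{d-1}d}I(v)\leq(1-\eta)^{-\gamma-\frac{d-1}2}(s+C_\eta/\ell)\Per(P).
\]
First let $\ell\to\infty$. Then let $P$ approach $\B$ and let $s$ decrease to its lower bound. Finally let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riesz}]
By \eqref{eq:scaling}, $M_\gamma(\lambda)=L_{\gamma,d}\lambda^{\gamma+d/2}+\lambda^\gamma I(\lambda^{d/2})$. Define $\sigma_{\gamma,d}$ by
\[
\sigma_{\gamma,d}\Per(\B)=\liminf_{v\to\infty}v^{-\frac{d-1}d}I(v).
\]
Formula \eqref{eq:weyl} for the ball shows that $\sigma_{\gamma,d}\leq\frac14L_{\gamma,d-1}$. Apply Proposition \ref{prop:compact} to a sequence that realizes this lower limit, so that $\Theta=\sigma_{\gamma,d}\Per(\B)$. By the isoperimetric inequality,
\begin{align}\label{eq:iso}
\sum_i\Per(E_i)\geq\Per(\B)\sum_i|E_i|^{\frac{d-1}d}\geq\Per(\B).
\end{align}
The left side is at most $C\Theta$, hence $\sigma_{\gamma,d}>0$. Proposition \ref{prop:compare} and \eqref{eq:iso} show that the lower limit is a limit. This proves (1).

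For (2), the sets $\sqrt{\lambda_j}\,\Omega_j$ satisfy the assumptions of Proposition \ref{prop:compact} with $R_j=\sqrt{\lambda_j}$ and $\Theta=\sigma_{\gamma,d}\Per(\B)>0$. Proposition \ref{prop:compare} now gives $\sum_i\Per(E_i)\leq\Per(\B)$, so equality holds throughout \eqref{eq:iso}. Hence there is only one set $E_i$, and it is a ball of unit volume up to a null set. Translates of a subsequence of $(\Omega_j)$ converge to it in $L^1_{\rm loc}$, and also in $L^1$ because the volumes agree. The argument applies to every subsequence, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
Put $\Phi_n(\lambda)=n\lambda-L_{1,d}\lambda^{1+d/2}$ and $\sigma=\sigma_{1,d}\Per(\B)$. For $|\Omega|=1$,
\begin{align}\label{eq:legendre}
\sum_{k=1}^n\mu_k(\Omega)=\max_{\lambda\geq0}\big(n\lambda-\Tr(\lambda-H_\Omega)_+\big)=\max_{\lambda\geq0}\big(\Phi_n(\lambda)-\E_1(\Omega,\lambda)\big),
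\end{align}
and the maximum is attained at $\lambda=\mu_n(\Omega)$. Moreover
\[
\Phi_n(t\Lambda_n)=n\Lambda_n\Big(t-\frac2{d+2}\,t^{1+\frac d2}\Big),
\]
which is strictly concave in $t$ and has its maximum $\frac d{d+2}n\Lambda_n$ at $t=1$. In particular $S_n<\infty$. Taking $\lambda=\Lambda_n$ in \eqref{eq:legendre} and using Theorem \ref{thm:riesz}(1), we find
\begin{align}\label{eq:Slower}
S_n\geq\Phi_n(\Lambda_n)-(\sigma+o(1))\Lambda_n^{\frac{d+1}2}.
\end{align}

Let $\Omega_n$ be as in (2); such sets exist by the definition of $S_n$. Put $\lambda_n=\mu_n(\Omega_n)$. By \eqref{eq:legendre} and \eqref{eq:Slower},
\begin{align}\label{eq:final}
\big(\Phi_n(\Lambda_n)-\Phi_n(\lambda_n)\big)+\E_1(\Omega_n,\lambda_n)=\Phi_n(\Lambda_n)-\sum_{k=1}^n\mu_k(\Omega_n)\leq(\sigma+o(1))\Lambda_n^{\frac{d+1}2}.
\end{align}
Both terms on the left are non-negative, and the right side is $o(n\Lambda_n)$. Thus $\lambda_n/\Lambda_n\to1$. Theorem \ref{thm:riesz}(1) then gives $\E_1(\Omega_n,\lambda_n)\geq(\sigma+o(1))\Lambda_n^{(d+1)/2}$, so \eqref{eq:final} is asymptotically an equality. This proves (1). It also shows that $\E_1(\Omega_n,\lambda_n)=(\sigma+o(1))\lambda_n^{(d+1)/2}$, and (2) follows from Theorem \ref{thm:riesz}(2).
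\end{proof}

\end{document}
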